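# A CLT for empirical processes indexed by convex sets and lattices, with time-dependent data

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d$ and every law on $\mathbb R^d$, we prove that the empirical process indexed by all Borel convex sets satisfies the uniform CLT if and only if this class is pre-Gaussian. The same is true of lower layers, of Lipschitz functions on any separable metric space, and of every separable class closed under maxima, minima and addition of constants. For time-dependent data these equivalences hold uniformly in time, under an $L$ condition that restricts only the time variable. The proofs use a one-sided comparison between empirical and Gaussian suprema, valid at every sample size.

## 1. Introduction

Let $X_1,X_2,\dots$ be independent with law $P$. Donsker's theorem says that the normalized empirical distribution function converges, uniformly over half-lines, to a Gaussian process. If half-lines are replaced by a larger class $\mathcal F$, the Gaussian limit must at least be bounded and uniformly continuous; that is, $\mathcal F$ must be pre-Gaussian. By Talagrand's theorem this is a property of the $L_2(P)$ distance alone, but in general it does not imply the CLT. The classical necessary and sufficient conditions add a requirement on the combinatorics of the whole sample.

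Kuelbs, Kurtz and Zinn (2013) sought conditions involving a single observation instead. For the sets $\{Y_t\le y\}$ determined by a real process $Y$, they found a sufficient one, the $L$ condition. We show that necessary and sufficient conditions of this kind exist for the classical large classes: convex sets, lower layers and Lipschitz functions. For each of them, and for every law, the CLT holds exactly when its limit exists. No density, dimension bound or entropy integral is assumed. The results remain true uniformly in time under an abstract form of the $L$ condition.

The argument has two parts. In the first, chaining bounds the empirical process by a Gaussian term plus a contribution from functions that are small in mean but large at many sample points. If the class is closed under maxima, we combine such functions from $r$ independent samples. Their contributions add, while the natural scale grows only by $\sqrt r$, and this gives a self-improving inequality (Theorem 5). Lattices are handled by applying it to $\mathcal F$ and to $-\mathcal F$.

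Convex sets are closed only under intersection, so they need a second part. The one-sided inequality shows that every region of small measure contains points of large half-space depth. From this we deduce that a sample has few subsets in convex position.

The results are stated in Section 4 and proved in Sections 5 and 6. Section 7 gives applications, and Section 8 shows that the hypotheses cannot be dropped.

## 2. Previous results and some definitions

Let $(S,\mathcal S,P)$ be a probability space and let $X_i$ be the coordinates of its infinite product. For $f\in L_2(P)$ write $Pf=\int f\,dP$ and
$$N_n(f)=\sum_{i\le n}f(X_i),\qquad \nu_n(f)=n^{-1/2}N_n(f)-n^{1/2}Pf .$$
Let $W$ be the isonormal process on $L_2(P)$, let $G(f)=W(f-Pf)$, and let $\rho_P$ be the $L_2$ distance of $G$. Sets are identified with their indicators. The letter $C$ denotes absolute constants.

**Definition 1.** A class $\mathcal F$ of square integrable functions is *pre-Gaussian* if $G$ has a version that is bounded and uniformly $\rho_P$-continuous on $\mathcal F$. We write $\mathcal F\in\mathrm{CLT}(P)$ if, in addition, $\nu_n$ converges in law to this version in $\ell_\infty(\mathcal F)$.

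**Definition 2.** The class $\mathcal F$ is *separable* if it has a countable subclass $\mathcal F_0$ that is dense in $\mathcal F$ in $L_2(P+\delta_{x_1}+\dots+\delta_{x_n})$ for all $n$ and all $x_1,\dots,x_n$.

For a separable class, $\nu_n$ has the same supremum and the same modulus of continuity on $\mathcal F$ as on $\mathcal F_0$. Put $F=\sup_{f\in\mathcal F}|f-Pf|$. The condition
$$u^2P(F>u)\to0\qquad(u\to\infty)\tag{1}$$
is necessary for the CLT [van der Vaart and Wellner (1996), Lemma 2.3.9]. We also set
$$\Gamma(\mathcal F)=\sup_T\mathbb E\max_{f\in T}G(f),\qquad \Gamma_n(\mathcal F)=\sup_T\mathbb E\max_{f\in T}\nu_n(f),$$
where $T$ runs over the finite subsets of $\mathcal F$. Note that $\Gamma(-\mathcal F)=\Gamma(\mathcal F)$.

We recall two results for comparison.

**Theorem 1** [Giné and Zinn (1984), Talagrand (1988)]. *A countable class of sets is in $\mathrm{CLT}(P)$ if and only if it is pre-Gaussian and the logarithm of the number of its traces on $\{X_1,\dots,X_n\}$ is $o(\sqrt n)$ in probability.*

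**Theorem 2** [Kuelbs, Kurtz and Zinn (2013)]. *Let $\{Y_t:t\in E\}$ be a real process. Let $F_t$ be the distribution function of $Y_t$, and put $\tilde F_t(y)=F_t(y-)+V(F_t(y)-F_t(y-))$, with $V$ an independent uniform variable. Let $\rho$ be the $L_2$ distance of a bounded, uniformly continuous, centered Gaussian process on $E$. Suppose that for some $L<\infty$ and all $t$ and $\varepsilon$,*
$$P^*\Big(\sup_{\rho(s,t)\le\varepsilon}|\tilde F_t(Y_s)-\tilde F_t(Y_t)|>\varepsilon^2\Big)\le L\varepsilon^2.\tag{2}$$
*Then the class of all sets $\{Y_t\le y\}$ is in $\mathrm{CLT}(P)$.*

Theorem 2 was derived from the bracketing CLT of Andersen, Giné, Ossiander and Zinn (1988).

Pre-Gaussianity is known to suffice in some special cases:

- for all subsets of a countable set, by the Borisov–Durst theorem [Dudley (1999), Section 7.3];
- under (1), for Vapnik–Červonenkis classes [Alexander (1987)];
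- for Lipschitz functions on the line [Giné and Zinn (1986)].

It does not suffice for certain Besov balls [Nickl (2006)].

For convex sets, the classical results concern regular laws. The CLT holds for the uniform law on the square [Bolthausen (1978)]. For the uniform law on a cube, convex sets in $\mathbb R^3$ and lower layers in $\mathbb R^2$ are not pre-Gaussian [Dudley (1979)]. We know of no earlier characterization for general laws when $d\ge2$.

## 3. The main conditions

**Definition 3.** A set $\mathcal L\subset L_2(P)$ is a *max-class* if $f\vee h\in\mathcal L$ and $f+a\in\mathcal L$ for all $f,h\in\mathcal L$ and $a\in\mathbb R$. It is a *translation lattice* if $\mathcal L$ and $-\mathcal L$ are both max-classes.

The second term is borrowed from Kaplansky (1948). Classes of sets fit this definition as follows. If $\mathcal C$ contains $\emptyset$ and $S$, let $\mathcal M(\mathcal C)$ consist of the simple functions $f$ with $\max f-\min f\le1$ and $\{f\ge y\}\in\mathcal C$ for all $y$. This class contains $\mathcal C$, and each of its members is a constant plus a convex combination of members of $\mathcal C$. Hence
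$$\Gamma(\mathcal M(\mathcal C))=\Gamma(\mathcal C).\tag{3}$$
If $\mathcal C$ is closed under finite unions, then $\mathcal M(\mathcal C)$ is a max-class. If $\mathcal C$ is closed under finite intersections, then $-\mathcal M(\mathcal C)$ is a max-class.

Now let $\mathcal F=\bigcup_{t\in E}\mathcal F_t$, with $\mathcal F_t\subset\mathcal L_t\subset L_2(P)$. Let $\rho$ be the $L_2$ distance of a centered Gaussian process $\zeta$ on $E$ whose paths are bounded and uniformly $\rho$-continuous.

**Definition 4.** The *$L$ condition* holds if for every $t\in E$ and $\varepsilon>0$ there is a measurable $D=D_{t,\varepsilon}\ge0$ with the following two properties. First, $P(D>u)\le\varepsilon^2/u^2$ for all $u>0$. Second, whenever $\rho(s,t)\le\varepsilon$ and $h\in\mathcal F_s$, there are $h^-,h^+\in\mathcal L_t$ such that
$$h^--D\le h\le h^++D\quad\text{a.e.},\qquad \|h^\pm-h\|_2\le\varepsilon.\tag{4}$$

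**Remark 1.** The condition compares different times and does not restrict the size of the classes $\mathcal F_t$. If $E$ is a single point, it holds with $h^\pm=h$ and $D=0$. Section 7.3 shows that (2) implies it.

## 4. The main results

Let $\mathcal K$ be the class of Borel convex subsets of $\mathbb R^d$.

**Theorem 3.** *For every $d$ and every Borel law $P$ on $\mathbb R^d$, we have $\mathcal K\in\mathrm{CLT}(P)$ if and only if $\mathcal K$ is pre-Gaussian.*

*More generally, let $Y_t:S\to\mathbb R^d$, $t\in E$, be measurable, and put $\mathcal F_t=\mathcal L_t=\{\{Y_t\in K\}:K\in\mathcal K\}$. If $\mathcal F$ is separable and the $L$ condition holds, then $\mathcal F\in\mathrm{CLT}(P)$ if and only if $\mathcal F$ is pre-Gaussian.*

The first statement is a special case of the second, because $\mathcal K$ is always separable. Indeed, for any finite Borel measure, a Borel convex set can be approximated from inside by the convex hull of a compact subset. That hull is a decreasing intersection of polytopes with rational vertices.

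**Theorem 4.** *Suppose that $\mathcal F$ is separable, each $\mathcal L_t$ is a translation lattice, $\sup_t\Gamma(\mathcal L_t)<\infty$, and the $L$ condition holds. Then $\mathcal F\in\mathrm{CLT}(P)$ if and only if $\mathcal F$ is pre-Gaussian and (1) holds. If $E$ is a single point, (1) can be omitted.*

*In particular, a separable translation lattice is in $\mathrm{CLT}(P)$ if and only if it is pre-Gaussian.*

Both theorems depend on the following inequality.

**Theorem 5.** *For every $P$ and every max-class $\mathcal L$,*
$$\Gamma(\mathcal L)\le\sup_{n\ge1}\Gamma_n(\mathcal L)\le C\,\Gamma(\mathcal L).$$

**Remark 2.** There are no absolute values in $\Gamma_n$. For a max-class, the deviations in the opposite direction can be of maximal size (Section 8).

## 5. Preliminaries for generic chaining

An *admissible sequence* on a countable set $T$ is an increasing sequence of partitions $\mathcal A_k$ with $|\mathcal A_0|=1$ and $|\mathcal A_k|\le2^{2^k}$. The cell of $\mathcal A_k$ containing $f$ is denoted by $A_k(f)$.

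**Theorem 6** [Talagrand (2005), Theorems 2.1.1 and 1.4.1]. *Let $\xi$ be a centered Gaussian process on a countable set $T$, with diameters measured in its $L_2$ distance.*

(i) *Some admissible sequence satisfies $\sup_f\sum_{k\ge0}2^{k/2}\operatorname{diam}A_k(f)\le C\,\mathbb E\sup_T\xi$.*

(ii) *If $\xi$ is bounded and uniformly continuous, some admissible sequence satisfies $\sup_f\sum_{k\ge m}2^{k/2}\operatorname{diam}A_k(f)\to0$ as $m\to\infty$.*

A proof of (ii) is given in the appendix of Kuelbs, Kurtz and Zinn (2013).

We also need a concentration inequality. If $Z=\sup_\phi N_n(\phi)$ over a countable family with $0\le\phi\le b$, then $Z/b$ is self-bounding. Therefore $\mathbb Ee^{Z/b}\le e^{2\mathbb EZ/b}$ [Boucheron, Lugosi and Massart (2013), Theorem 6.12], and
$$\Pr(Z>2\mathbb EZ+by)\le e^{-y}.\tag{5}$$

Let $T$ be a countable class of square integrable functions, with a pseudometric $\lambda(f,h)\ge\|f-h\|_2$. Fix an admissible sequence, a number $\eta>0$, and integers $m\ge0$ and $n\ge1$. Choose one point in each cell, and let $\pi_kf$ be the point chosen in $A_k(f)$. Put
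$$\Delta_k(f)=\operatorname{diam}_\lambda A_k(f)+\eta2^{-k},\qquad \gamma_m=\sup_f\sum_{k\ge m}2^{k/2}\Delta_k(f).$$
For $k\ge m$ put $a_k(f)=\sqrt n\,2^{-k/2}\Delta_k(f)$, and let $a_{m-1}=\infty$. We omit $f$ when it is understood. Then
$$a_{k+1}\le a_k/\sqrt2,\qquad \sum_{k\ge j}2a_k\le7a_j,\qquad \sqrt n\,\Delta_k^2/a_k=2^{k/2}\Delta_k.\tag{6}$$
Finally, for $k\ge m$ define
$$\beta_k(h)=\min\{(h-\pi_kh-a_k(h))_+,\,2a_{k-1}(h)\},\qquad Z_k(f)=\sup_{h\in A_k(f)}N_n(\beta_k(h)),$$
$$\sigma_{m,n}=n^{-1/2}\sup_{f\in T}\sum_{k\ge m}\mathbb EZ_k(f).$$

The next bound is chaining with truncation, as in Ossiander (1987) and Talagrand (2005). What matters for us is that the supremum over $f$ in $\sigma_{m,n}$ lies outside the expectation.

**Proposition 1.** *If $\gamma_m<\infty$, then*
$$\mathbb E\sup_{f\in T}\nu_n(f-\pi_mf)\le C\gamma_m+2\sigma_{m,n}+R.$$
*Here $R=0$ if $m=0$. If $m\ge1$, then for any $\theta>0$ one may take $R=C2^m\theta+2\sqrt n\,P(F_T-\theta\sqrt n)_+$, where $F_T=\sup_{f\in T}|f|$.*

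*Proof.* Let $[x]_a$ denote $x$ truncated to $[-a,a]$, and let $u_k=[f-\pi_kf]_{a_k}$. Since $a_k\to0$,
$$f-\pi_mf=(f-\pi_mf-u_m)+\sum_{k>m}(u_{k-1}-u_k).$$
Put $\beta'_k=(|f-\pi_kf|-a_k)_+$. The first term above lies between $-\beta'_m$ and $\beta_m(f)$.

For $k>m$, write $a=a_{k-1}$, $p=f-\pi_kf$ and $q=\pi_kf-\pi_{k-1}f$. Then
$$u_{k-1}-u_k=\big([p+q]_a-[u_k+q]_a\big)+\big([u_k+q]_a-[q]_a-u_k\big)+[q]_a .$$
The first bracket lies between $-\beta_k'$ and $\beta_k(f)$. Since $|u_k|\le3a/4$, the second bracket has absolute value at most $w_k=aI_{\{|q|>a/4\}}$.

We have $Pw_k\le16\Delta_{k-1}^2/a_{k-1}$. The inequality $(x-c)_+\le x^2/(4c)$ gives $P\beta'_k\le\Delta_k^2/a_k$. So with $v_k=[q]_a+w_k$, (6) yields
$$\nu_n(f-\pi_mf)\le\sum_{k>m}\nu_n(v_k)+n^{-1/2}\sum_{k\ge m}Z_k(f)+C\gamma_m.\tag{7}$$

Both $v_k$ and $Z_k(f)$ depend on $f$ only through $A_k(f)$. Moreover $|v_k|\le2a_{k-1}$ and $\|v_k\|_2\le5\Delta_{k-1}$. Apply Bernstein's inequality and (5) to each cell of $\mathcal A_k$, at probability level $e^{-2^kx}$. For $x\ge1$ we have $\sum_k2^{2^k}e^{-2^kx}\le Ce^{-x}$. Hence there is a random variable $\chi\ge0$ with $\mathbb E\chi\le C$ such that, for all $f$ and all $k>m$,
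$$\nu_n(v_k)\le\chi2^{k/2}\Delta_{k-1},\qquad Z_k(f)\le2\mathbb EZ_k(f)+\chi\sqrt n\,2^{k/2}\Delta_{k-1}.$$

It remains to treat $Z_m$. If $m=0$, it does not depend on $f$, and we simply take its expectation. If $m\ge1$, then
$$\beta_m(h)\le\min\{\beta_m(h),2\theta\sqrt n\}+2(F_T-\theta\sqrt n)_+ .$$
Applying (5) to the first part in each cell gives $Z_m(f)\le2\mathbb EZ_m(f)+R'$ for all $f$, where $R'$ does not depend on $f$ and $\mathbb ER'\le\sqrt n\,R$. Inserting these bounds in (7) finishes the proof. ∎

## 6. Proofs of the main results

### 6.1. Maxima of independent copies and the proof of Theorem 5

**Lemma 1.** *In the setting of Proposition 1, suppose that for each $f\in T$ there are*

- *a max-class $\mathcal L\ni f$ with $\sup_N\Gamma_N(\mathcal L)\le\Lambda$, and*
- *functions $D_k\ge0$, $k\ge m$, with $P(D_k>u)\le\Delta_k(f)^2/u^2$ for all $u>0$,*

*such that every $h\in A_k(f)$ has an $h^+\in\mathcal L$ with $h\le h^++D_k$ a.e. and $\|h^+-h\|_2\le\Delta_k(f)$. Then for every integer $r\ge1$,*
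$$\sigma_{m,n}\le C\big(r\gamma_m+\Lambda/\sqrt r\big).$$

*Proof.* Fix $f$. By monotone convergence, we may restrict $k$ to a finite range $m\le k\le M$ and take each supremum $Z_k(f)$ over a finite subset of $A_k(f)$. Let $h_k$ be a maximizer, chosen measurably. With $c_k=a_k/4$, define the random function
$$J=\max_k\,(h_k^+-f-c_k)_+ .$$
It has finitely many possible values, and $f+J=f\vee\max_k(h_k^+-c_k)$ belongs to $\mathcal L$. Since $\|h_k^+-f\|_2\le2\Delta_k$, (6) gives
$$PJ\le\sum_k4\Delta_k^2/a_k\le4\gamma_m/\sqrt n.\tag{8}$$

Almost everywhere we have
$$h_k-\pi_kf-a_k\le(J-c_k)+(f-\pi_kf-c_k)+(D_k-c_k).$$
Therefore
$$\beta_k(h_k)\le\min\{(J-c_k)_+,2a_{k-1}\}+(f-\pi_kf-c_k)_++(D_k-c_k)_+ .$$
The last two functions are nonrandom, and their integrals add up to at most $5\Delta_k^2/a_k$.

To sum the first terms at a given point, let $j$ be the first index with $c_j<J$ at that point. The terms with $k<j$ vanish, and the $j$th is at most $J$. By (6), the later terms add up to at most $7a_j\le28J$. If there is no such $j$, all the terms vanish. Consequently
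$$\sum_k\mathbb EZ_k(f)\le29\,\mathbb EN_n(J)+5\sqrt n\,\gamma_m.\tag{9}$$

Now split $X_1,\dots,X_{rn}$ into $r$ blocks of length $n$. Construct $J_1,\dots,J_r$ from these blocks in the same way, and let $J^*=\max_iJ_i$. Then $f+J^*\in\mathcal L$, and $PJ^*\le4r\gamma_m/\sqrt n$ by (8). Since $J^*\ge J_i$ on the $i$th block and $\mathbb E\nu_{rn}(f)=0$,
$$r\,\mathbb EN_n(J)\le\mathbb EN_{rn}(J^*)=rn\,\mathbb E\,PJ^*+\sqrt{rn}\;\mathbb E\nu_{rn}(f+J^*)\le4r^2\sqrt n\,\gamma_m+\sqrt{rn}\,\Lambda .$$
Divide by $r\sqrt n$ and use (9). ∎

*Proof of Theorem 5.* The first inequality follows from the finite-dimensional CLT and the boundedness of second moments.

For the second, assume $\Gamma(\mathcal L)<\infty$ and fix $f_1,\dots,f_l\in\mathcal L$. Let $\mathcal L'\subset\mathcal L$ consist of the functions $\max_{i\in I}(f_i+b_i)$, with $\emptyset\ne I\subset\{1,\dots,l\}$ and $b_i\in\mathbb R$. This is a max-class.

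We first check that $\Lambda=\sup_n\Gamma_n(\mathcal L')$ is finite. Constants do not affect $\nu_n$, so we may normalize $\max_Ib_i=0$. The resulting class has the square integrable envelope $\max_i|f_i|$. It is VC-subgraph, being a finite union of finite maxima of the nested families $\{f_i+b\}$. Finiteness follows from the uniform entropy bound [van der Vaart and Wellner (1996), Lemma 2.6.18, Theorems 2.6.7 and 2.14.1].

Let $T$ be a finite set of centered members of $\mathcal L'$, and let $\lambda$ be the $L_2$ distance. By Theorem 6(i), we can arrange $\gamma_0\le C(\Gamma(\mathcal L)+\eta)$. Lemma 1 applies with the max-class $\mathcal L'$, $h^+=h$ and $D_k=0$. Since $\pi_0f$ does not depend on $f$, Proposition 1 gives
$$\mathbb E\max_T\nu_n\le Cr(\Gamma(\mathcal L)+\eta)+C\Lambda/\sqrt r .$$
Let $\eta\to0$ and take the supremum over $T$ and $n$. We obtain $\Lambda\le Cr\,\Gamma(\mathcal L)+C\Lambda/\sqrt r$. Choose $r$ with $C/\sqrt r\le1/2$. As $\Lambda$ is finite, it follows that $\Lambda\le2Cr\,\Gamma(\mathcal L)$. The functions $f_1,\dots,f_l$ were arbitrary, so the theorem is proved. ∎

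### 6.2. Proof of Theorem 4

Only sufficiency needs proof. Let $T=\{f-Pf:f\in\mathcal F_0\}$. For each member $f$ of $T$, fix a time $t(f)$ whose class $\mathcal F_{t(f)}$ contains the corresponding uncentered function.

Take $W$ and $\zeta$ independent. The process $W(f)+\zeta(t(f))$ on $T$ is bounded and uniformly continuous for its $L_2$ distance
$$\lambda(f,h)=\big(\|f-h\|_2^2+\rho^2(t(f),t(h))\big)^{1/2}.\tag{10}$$
By Theorem 6(ii), with $\eta=1$, we can arrange $\gamma_m\to0$.

Let $\Lambda=C\sup_t\Gamma(\mathcal L_t)$. The classes $\mathcal L_t$ are invariant under adding constants, so (4) survives centering. By Theorem 5, Lemma 1 therefore applies to $T$, with $\mathcal L=\mathcal L_{t(f)}$ and $D_k=D_{t(f),\Delta_k(f)}$. It also applies to $-T$, using $-\mathcal L_{t(f)}$ and $-h^-$.

By (1), $\sqrt n\,P(F-\theta\sqrt n)_+\to0$ for each $\theta>0$. In Proposition 1, let $n\to\infty$ and then $\theta\to0$. This gives
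$$\limsup_n\mathbb E\sup_T|\nu_n(f-\pi_mf)|\le C\big(r\gamma_m+\Lambda/\sqrt r\big).$$
Letting $m\to\infty$ and then $r\to\infty$, we conclude that
$$\lim_m\limsup_n\mathbb E\sup_T|\nu_n(f-\pi_mf)|=0.\tag{11}$$
The finite partition criterion for tightness [van der Vaart and Wellner (1996), Theorem 1.5.6] now gives $\mathcal F_0\in\mathrm{CLT}(P)$. So $\nu_n$ is asymptotically $\rho_P$-equicontinuous on $\mathcal F_0$, and by separability on $\mathcal F$. Since $\mathcal F$ is totally bounded, $\mathcal F\in\mathrm{CLT}(P)$.

Finally, suppose there is a single lattice $\mathcal L$, and enumerate $T$ as $f_1,f_2,\dots$. Each function $\max_{i\le l}f_i$ belongs to $\mathcal L$. Its $\rho_P$ distance from $f_1$ is therefore at most $\sqrt{2\pi}\,\Gamma(\mathcal L)$. Its mean lies between $0$ and $\Gamma_1(\mathcal L)\le C\Gamma(\mathcal L)$. By Fatou's lemma, $\sup_if_i\in L_2(P)$. The same holds for $\inf_if_i$. Thus $F\in L_2(P)$, and (1) holds. ∎

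### 6.3. Subsets in convex position

In this subsection, $\mathcal F$ is the class of Theorem 3 and is assumed pre-Gaussian. Since $W(f)=G(f)+W(1)Pf$, the process $W$ is bounded and uniformly continuous on $\mathcal F$ for the $L_2$ distance.

Fix $t$. Let $\mu$ be the product of the law of $Y_t$ with Lebesgue measure on $[0,1]$. The extra coordinate serves to split atoms and to break ties; geometric notions refer only to the $\mathbb R^d$ coordinate. For a Borel set $R\subset\mathbb R^d\times[0,1]$, put
$$\operatorname{depth}_R(y)=\inf\{\mu(R\cap H):H\text{ a closed half-space containing }y\}.$$
This function is upper semicontinuous. The set on which it is small is the wet part of Bárány and Larman (1988).

**Lemma 2.** *For each $\varepsilon>0$ there is $u_\varepsilon>0$, independent of $t$, with the following property. Put $\tau(u)=\min(u,u_\varepsilon)^2/\varepsilon^2$. Then every $R$ with $\mu(R)=u>0$ contains a Borel set $V$ with $\mu(V)=\tau(u)$ on which $\operatorname{depth}_R\ge\tau(u)$.*

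*Proof.* Extend $W$ to an isonormal process on $S\times[0,1]$. Let
$$\omega(u)=\sup_U\mathbb E\sup_{f\in\mathcal F_0}W(fI_U),$$
where $U$ runs over the sets of measure at most $u$. Given $\delta>0$, choose $\pi:\mathcal F_0\to\mathcal F_0$ with finite range such that $\mathbb E\sup_fW(f-\pi f)\le\delta$. The process $W(\,\cdot\,I_U)$ is a conditional expectation of $W$. Hence $\omega(u)\le\delta+(2u\log|\pi\mathcal F_0|)^{1/2}$, and so $\omega(u)\to0$ as $u\to0$.

Let $\tau>0$, let $U=\{z\in R:\operatorname{depth}_R(z)<\tau\}$, and let $w=\mu(U)$. We claim that
$$w\le\max\{2\tau,\;C\omega(u)\sqrt\tau\}.\tag{12}$$
Suppose $w\ge2\tau$. Draw $N=\lfloor w/(2\tau)\rfloor\ge w/(4\tau)$ independent points from $Q=\mu(\,\cdot\mid U)$. Each lies in a closed half-space of $Q$-measure less than $\tau/w$. The complement of the union of these half-spaces is convex, has $Q$-measure at least $1/2$, and contains none of the $N$ points.

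Apply Theorem 5 to the max-class $-\mathcal M(\mathcal K)$ under $Q$. By (3) and the separability of $\mathcal K$,
$$\sqrt N/2\le C\,\Gamma^Q(\mathcal K)\le C\omega(u)/\sqrt w .$$
For the last step, the bridge for $Q$ is a conditional expectation of the isonormal process for $Q$, which has the law of $w^{-1/2}W(\,\cdot\,I_U)$ after pulling $U$ back to $S\times[0,1]$. This proves (12).

Choose $u_\varepsilon\le\varepsilon^2/4$ with $C\omega(u_\varepsilon)\le\varepsilon/2$. For $u\le u_\varepsilon$ and $\tau=\tau(u)$, we have $\tau\le u/4$, and (12) gives $w\le u/2$. Since $\mu$ has no atoms, $R\setminus U$ contains a suitable $V$. For $u>u_\varepsilon$, apply this to a subset of $R$ of measure $u_\varepsilon$. ∎

Call a finite indexed family of points *in convex position* if none of them lies in the convex hull of the others. Let $M_n(t)$ be the number of sets $I\subset\{1,\dots,n\}$ for which $(Y_t(X_i))_{i\in I}$ is in convex position. The trace of a convex set on the sample is determined by the vertices of the hull of that trace. So $\mathcal F_t$ has at most $M_n(t)$ traces.

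The next proof combines a branching argument, in the spirit of the container method of Kleitman and Winston (1982), with the basis counting of Clarkson and Shor (1989). A related use of depth appears in Hayakawa, Lyons and Oberhauser (2023).

**Lemma 3.** *Let $\kappa_n=\sup_t\log\mathbb EM_n(t)$. Then $\kappa_n=o(\sqrt n)$.*

*Proof.* Fix $t$, $n$ and $\varepsilon$, and let $\tau(\cdot)$ be as in Lemma 2. Define
$$\Xi(R)=\sum_{k\ge0}\frac{n^k}{k!}\,\mu^k\{(z_1,\dots,z_k)\in R^k\text{ in convex position}\}.$$
Then $\mathbb EM_n(t)\le\Xi(\mathbb R^d\times[0,1])$, and always $\Xi(R)\le e^{n\mu(R)}$.

Choose $C_d\ge1$ such that $C_dx^{1/4}\ge\log(1+3x^{d+1})$ for all $x\ge1$. Put
$$g(u)=C_d\,n\min\{1,(n\tau(u))^{-3/4}\},\qquad\psi(u)=\int_0^ug .$$
We prove by induction on $\lfloor n\mu(R)\rfloor$ that
$$\Xi(R)\le e^{\psi(\mu(R))}.\tag{13}$$
Write $u=\mu(R)$, $\tau=\tau(u)$ and $g=g(u)$. If $n\tau\le1$, then $\psi(u)\ge nu$ and (13) is clear.

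Suppose that $x=n\tau>1$. Then $g\tau=C_dx^{1/4}\ge1$. The function $g(\cdot)$ is nonincreasing. So if $R'\subset R$ has measure $s\ge\tau>1/n$, the induction hypothesis gives
$$\Xi(R\setminus R')\le e^{\psi(u)-gs}\le e^{\psi(u)+1-g\tau}\,e^{-s/\tau}.\tag{14}$$

Take $V$ from Lemma 2. A configuration either misses $V$ or has a point in $V$. Hence
$$\Xi(R)\le\Xi(R\setminus V)+n\int_V\Xi^y(R)\,\mu(dy,dv),\tag{15}$$
where $\Xi^y(R)$ is the sum defining $\Xi(R)$, restricted to configurations whose hull does not contain $y$.

Fix $y$ with $\operatorname{depth}_R(y)\ge\tau$. To each point $z=(y',v')\in R$ attach the constraint
$$\langle p,y'-y\rangle\ge1+v',\qquad p\in\mathbb R^d .$$
If the hull of a finite configuration $b$ misses $y$, then its constraints are feasible. Let $p(b)$ be their solution of least norm, with $p(\emptyset)=0$. Let $R(b)$ be the set of points of $R$ whose constraints $p(b)$ violates, and let $s(b)=\mu(R(b))$. The set $R(b)$ contains every point of $R$ with $\langle p(b),y'-y\rangle\le0$. Therefore $s(b)\ge\tau$.

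Call $b$ a *basis* if it has at most $d$ points, is feasible, and all its constraints are tight at $p(b)$. Let $B_j\subset R^j$ be the set of bases with $j$ points. By the Kuhn–Tucker conditions and Carathéodory's theorem for cones, every feasible configuration contains a basis $b$ with the same least solution. Its remaining points avoid $R(b)$. Thus
$$\Xi^y(R)\le\sum_{j=0}^d\frac{n^j}{j!}\int_{B_j}\Xi(R\setminus R(b))\,\mu^j(db).\tag{16}$$

We claim that
$$\sum_{j=0}^d\frac{\tau^{-j}}{j!}\int_{B_j}e^{-s(b)/\tau}\,\mu^j(db)\le1.\tag{17}$$
Let $\Pi$ be a Poisson process on $R$ with intensity $\mu/\tau$. By the Mecke formula, the left side is the expected number of bases $b\subset\Pi$ with $\Pi\cap R(b)=\emptyset$. Any such basis has $p(b)=p(\Pi)$. If there were two, some basis $b\subset\Pi$ would have a point of $\Pi\setminus b$ whose constraint is tight at $p(b)$. This has probability zero, because the coordinate $v'$ is uniform. So (17) holds.

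By (14), (16) and (17), we have $\Xi^y(R)\le e^{\psi(u)+1-g\tau}x^d$. Now (14) and (15) give
$$\Xi(R)\le e^{\psi(u)-g\tau}(1+3x^{d+1})\le e^{\psi(u)},$$
which completes the induction.

Finally,
$$\psi(1)\le C_d\,n\int_0^\infty\min\{1,(nu^2/\varepsilon^2)^{-3/4}\}\,du+C_d\,n^{1/4}(\varepsilon/u_\varepsilon)^{3/2}=3C_d\,\varepsilon\sqrt n+O(n^{1/4}),$$
uniformly in $t$. Since $\varepsilon$ is arbitrary, the lemma follows. ∎

### 6.4. Proof of Theorem 3

Assume that $\mathcal F$ is pre-Gaussian. Let $T=\mathcal F_0$, without centering. Choose $t(f)$ with $f\in\mathcal F_{t(f)}$, and define $\lambda$ by (10). As in Section 6.2, we can arrange $\gamma_m\to0$, and it suffices to prove (11). The functions are bounded, so the term $R$ in Proposition 1 disappears on letting $n\to\infty$ and then $\theta\to0$.

Each $\mathcal F_t$ is closed under intersections. By (3) and Theorem 5, Lemma 1 applies to $-T$, with $\mathcal L=-\mathcal M(\mathcal F_{t(f)})$ and $\Lambda=C\Gamma(\mathcal F)$. This controls $\sup_T\nu_n(\pi_mf-f)$ exactly as before.

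It remains to bound $\sigma_{m,n}$ for $T$ itself. We first record a consequence of Lemma 3. Let $B$ be a fixed indicator, and let $Z=\sup_hN_n((h-B)_+)$ over countably many $h\in\mathcal F_t$ with $P(h-B)_+\le\delta$. The sample produces at most $M_n(t)$ distinct vectors $((h-B)_+(X_i))_{i\le n}$, each of Euclidean norm at most $\sqrt Z$. Symmetrization and the sub-Gaussian maximal inequality give
$$\mathbb EZ\le n\delta+2\,\mathbb E\sqrt{2Z\log M_n(t)}\le n\delta+\tfrac12\mathbb EZ+4\kappa_n .$$
Hence
$$\mathbb EZ\le2n\delta+8\kappa_n.\tag{18}$$

Fix $f\in T$, and let $j$ be the first $k\ge m$ with $a_k<1$. All members of $T$ are indicators, so $Z_k(f)=0$ for $k<j$. Also
$$\Delta_j^2=(2^{j/2}\Delta_j)\,a_j/\sqrt n\le\gamma_m/\sqrt n .$$
Apply the $L$ condition at $t(f)$ with $\varepsilon=\Delta_j$. For $k\ge j$ and $h\in A_k(f)$, we obtain almost everywhere
$$\beta_k(h)\le\min\{1,2a_{k-1}\}\big((h^+-\pi_kf)_++I_{\{D\ge1\}}\big).$$
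Here $P(D\ge1)\le\Delta_j^2$ and $P(h^+-\pi_kf)_+\le\|h^+-\pi_kf\|_2^2\le4\Delta_j^2$. By (6), $\sum_{k\ge j}\min\{1,2a_{k-1}\}\le8$. So (18) yields
$$\sigma_{m,n}\le8\big(9\gamma_m+8\kappa_n/\sqrt n\big).$$
By Lemma 3 and Proposition 1,
$$\limsup_n\mathbb E\sup_T\nu_n(f-\pi_mf)\le C\gamma_m .$$
This proves (11), and with it the theorem. ∎

## 7. Some examples

### 7.1. Lipschitz functions

**Corollary 1.** *Let $P$ be a law with finite second moment on a separable metric space. The class of $1$-Lipschitz functions is in $\mathrm{CLT}(P)$ if and only if it is pre-Gaussian.*

*Proof.* The class is a translation lattice. It is separable: take finite minima of the functions $q+\operatorname{dist}(\cdot,x)$, with $q$ rational and $x$ in a countable dense set. Apply Theorem 4. ∎

This extends the result of Giné and Zinn (1986) from the line to every separable metric space. It also characterizes the Donsker hypothesis under which Hundrieser, Klatt, Munk and Staudt (2024) obtain limit laws for the empirical $1$-Wasserstein distance.

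There is a time-dependent version. Let $Y$ take values in a bounded separable metric space. Suppose that $\|\operatorname{dist}(Y_s,Y_t)\|_2\le\rho(s,t)$ and that
$$P^*\Big(\sup_{\rho(s,t)\le\varepsilon}\operatorname{dist}(Y_s,Y_t)>u\Big)\le\varepsilon^2/u^2$$
for all $t$, $\varepsilon$ and $u$. For $h=\phi(Y_s)$ with $\phi$ $1$-Lipschitz, take $h^\pm=\phi(Y_t)$. The $L$ condition holds. So the class of all such $\phi(Y_t)$, if separable, satisfies the CLT exactly when it is pre-Gaussian.

### 7.2. Lower layers

Theorem 4, applied with the lattice $\mathcal M(\mathcal C\cup\{\emptyset,S\})$, gives the following.

**Corollary 2.** *A separable class of sets $\mathcal C$ that is closed under finite unions and intersections is in $\mathrm{CLT}(P)$ if and only if it is pre-Gaussian.*

This covers the Borel lower layers of $\mathbb R^d$, and those of $C[0,1]$ with the pointwise order, for every law. To check separability, approximate a lower layer and its complement from inside by compact sets $A$ and $A'$. For $x\in A$ and $x'\in A'$, there are a coordinate $t$ (rational in the case of $C[0,1]$) and a rational $q$ with $x(t)<q<x'(t)$. By compactness, a finite union of finite intersections of sets $\{z:z(t)\le q\}$ contains $A$ and misses $A'$.

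### 7.3. The earlier $L$ condition

Assume (2), and include $V$ in the sample space. The variable $U_t=\tilde F_t(Y_t)$ is uniform, and $\{Y_t\le y\}=\{U_t\le F_t(y)\}$ a.s. Let $\mathcal L_t$ be the lattice $\mathcal M$ built on the nested sets $\{U_t\le v\}$. The numbers $\Gamma(\mathcal L_t)$ all equal the expected maximum of a Brownian bridge.

For $h=I_{\{Y_s\le y\}}$, take
$$h^+=I_{\{U_t\le F_t(y)+\varepsilon^2\}},\qquad h^-=I_{\{U_t<F_t(y)-\varepsilon^2\}}.$$
Let $D$ be the indicator of a measurable cover of the event in (2). Off that event $h^-\le h\le h^+$, so $\|h^\pm-h\|_2^2\le(L+2)\varepsilon^2$. Thus Definition 4 holds with $\rho$ replaced by $\sqrt{L+2}\,\rho$. Kuelbs, Kurtz and Zinn show that (2) also implies pre-Gaussianity. So for separable classes, their passage from the Gaussian limit to the CLT is a special case of Theorem 4.

At the other extreme, take $E=\mathcal F$ and $\mathcal L_f=\{f+a:a\in\mathbb R\}$. Then Theorem 4 is the bracketing CLT of Andersen, Giné, Ossiander and Zinn (1988), for separable classes.

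### 7.4. Vector-valued processes

Let $Y$ be $\mathbb R^d$-valued, and let $K^{\delta}$ and $K^{-\delta}$ be the outer and inner parallel sets of a convex set $K$. Suppose that for each $t$ and $\varepsilon$ there is $\delta>0$ such that
$$P^*\Big(\sup_{\rho(s,t)\le\varepsilon}|Y_s-Y_t|\ge\delta\Big)\le\varepsilon^2,\qquad \sup_{K\in\mathcal K}P(Y_t\in K^{\delta}\setminus K^{-\delta})\le\varepsilon^2 .$$
Taking $h^\pm=I_{\{Y_t\in K^{\pm\delta}\}}$ verifies the $L$ condition for $\sqrt2\,\rho$. By Theorem 3, the class $\{\{Y_t\in K\}:t\in E,\ K\in\mathcal K\}$, if separable, satisfies the CLT exactly when it is pre-Gaussian.

## 8. Examples where the CLT fails

The first three examples use independent events, as in Section 8.4 of Kuelbs, Kurtz and Zinn (2013). Let $B_k$, $k\ge8$, be independent with $P(B_k)=(\log k)^{-2}$. For every $n$ we have $\sum_kP(B_k)^n=\infty$. By the Borel–Cantelli lemma, infinitely many $B_k$ contain the whole sample. Thus $\sup_k\nu_n(B_k)=\sqrt n$ a.s.

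*Closure under one operation is not enough.* Let $\mathcal C$ consist of the finite intersections $B_I=\bigcap_{k\in I}B_k$. If $P(B_I)\ge\varepsilon^2$, then
$$\sum_{k\in I}\log k\le\prod_{k\in I}\log k\le1/\varepsilon .$$
At most $e^{2/\varepsilon}\prod_k(1+k^{-2})$ sets $I$ satisfy this. So $\mathcal C$ has $L_2$ entropy $O(1/\varepsilon)$, and it is pre-Gaussian by Dudley's theorem. It is closed under intersections, yet it fails the CLT. Hence Theorem 5 has no two-sided version, and Theorem 3 does require the geometry of Lemma 3.

*Invariance under constants is needed.* The functions $2k+I_{B_k}$ are totally ordered, so they form a lattice. This lattice is pre-Gaussian and fails the CLT.

*The $L$ condition cannot be omitted.* The class $\{B_k\}$ is a pre-Gaussian union of one-element classes, each contained in a translation lattice with $\Gamma=0$. It fails the CLT.

*Separability cannot be omitted.* Under Lebesgue measure, the finite subsets of $[0,1]$ form a pre-Gaussian lattice of sets on which $\sup\nu_n=\sqrt n$.
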